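\documentclass[12pt,twoside]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\rank}{\operatorname{rank}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Strict positivity]{Strict positivity of the moduli part}
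\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moduli part of a family of klt Calabi--Yau pairs carries a natural
metric with semi-positive curvature. We prove that the curvature dominates
a K\"ahler form wherever the Kodaira--Spencer map is injective. This is an
infinitesimal Torelli theorem for all klt Calabi--Yau pairs: the
deformations need not be equisingular, and the base may be singular.

We apply it to the effective adjunction conjecture of Prokhorov and
Shokurov. For families of unobstructed Calabi--Yau varieties with isolated
singularities, terminal threefolds for instance, a multiple of the moduli
part which depends only on the dimension of the fibers is base point free.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

In Kodaira's formula $K_S=f^*(K_C+B_C+M_C)$ for a minimal elliptic surface,
the moduli part is given by
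$$
\calO_C(12M_C)\simeq J^*\calO_{\bP^1}(1).
$$
This says more than that $M_C$ is semi-ample. The period behind $J$ detects
every first order deformation of an elliptic curve, and the constant $12$
does not depend on the surface.

For a $K$-trivial fibration of any dimension, Ambro~\cite{Am04} showed that
the moduli part stabilizes to a nef divisor on a birational model of the
base. If the boundary is effective on the generic fiber, this divisor is
semi-ample, by Bakker, Filipazzi, Mauri and Tsimerman~\cite{BFMT}. We are
concerned here with the two finer properties. We prove the first one for all
klt fibers, and we deduce a case of the second.

Let $f\colon (X,B)\to S$ be a flat family of klt Calabi--Yau pairs over a
reduced complex base (Definition~\ref{fam}). Locally on $S$, there is a
generator $\sigma$ of $r(K_{X/S}+B)$ for some $r$. The {\em Hodge metric}
on the moduli part has the local weight
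$$
\varphi(s)=-\log\int_{X_s}|\sigma_s|^{2/r}.
$$
Its curvature $dd^c\varphi$ is the {\em Weil--Petersson current}. Our main
result is the following.

\begin{thm}\label{main}
The function $\varphi$ is continuous and plurisubharmonic on $S$. Assume
that the Kodaira--Spencer map is injective on the Zariski tangent space of
$S$ at a point $o$, and let $z_1,\ldots,z_l$ embed a neighborhood of $o$
in $\C^l$. Then there exists $\epsilon>0$ such that
$$
\varphi-\epsilon\sum_j|z_j|^2
$$
is plurisubharmonic near $o$.
\end{thm}

If $f$ is smooth and $B=0$, this is the local Torelli theorem, in the metric
form due to Tian and Todorov~\cite{Ti,To}. For singular fibers,
semi-positivity is known in great generality~\cite{BP}, and strict positivity
is known at the general point of the base, where the family has a
simultaneous resolution~\cite{Am05} (see also~\cite{CGP}). The boundedness
of $\varphi$ at a canonical fiber goes back to Wang~\cite{Wa}. For isolated
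singularities, Hodge-theoretic descriptions of first order deformations are
found in~\cite{NS,FL}. The new point in Theorem~\ref{main} is the lower bound
at the degenerate fibers, uniformly in all directions. It does not follow
from ampleness: a ramified base change preserves ampleness, and it can make
the Weil--Petersson form degenerate.

The second property is the {\em effective adjunction conjecture} of Prokhorov
and Shokurov~\cite[Conjecture 7.13]{PS}. It predicts that a multiple of the
moduli part which depends only on the dimension and on the horizontal
coefficients is free. It is known in relative dimension one~\cite{PS}; for
surface and abelian fibers, see~\cite{Fu,ABB}. The denominators of the moduli
part have recently been bounded (see~\cite{HLS} and the work of OpenAI
discussed there). The difficulty with Calabi--Yau fibers of dimension at least
three is that their polarizations are not known to be bounded, and their
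period domains are not Hermitian.

Fix $n\ge 3$. Let $\calM$ be the moduli stack of polarized $n$-folds $X$ with
canonical singularities, $\omega_X\simeq\calO_X$ and
$H^1(\calO_X)=H^2(\calO_X)=0$, and let $\lambda$ be its Hodge line bundle.
Let $\calC$ be the normalization of a quasi-compact open part of an
irreducible component of $\calM$. Call a prime divisor of $\calC$
{\em cuspidal} if $\calC\to\calM$ is ramified at its generic point, and let
$\calC^\circ$ be the complement of the cuspidal divisors.

\begin{thm}\label{eff}
There exists a positive integer $m$, depending only on $n$, with the following
property. If the general member of $\calC$ has at most isolated singularities
and unobstructed deformations (for instance, if it is smooth), then
$\lambda^{\otimes m}|_{\calC^\circ}$ is generated by global sections.
\end{thm}

\begin{cor}\label{unob}
Let $f\colon X\to Y$ be a flat projective morphism to a variety, whose fibers
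are $n$-folds as above with unobstructed deformations. Assume that the
general fiber has at most isolated singularities. Then
$(f_*\omega_{X/Y})^{\otimes m}$ is generated by global sections. In
particular, one integer $m$ works for all families of terminal Calabi--Yau
threefolds.
\end{cor}

These results fall short of the conjecture. We obtain nothing along the
cuspidal divisors, and we do not treat degenerations without a klt limit.

The proof of Theorem~\ref{main} does not compute the limit of the period map.
By duality on the singular fibers, each $dz_j$ comes from a cohomology class
of K\"ahler differentials on the total space. Such a class is represented by
a smooth form on an ambient projective space, so its $L^2$-norm stays bounded
when the fibers degenerate. For Theorem~\ref{eff}, we write a canonical bundle
formula for the moduli space itself. It is the algebraic form of the known
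lower bound for the Ricci curvature of the Weil--Petersson metric (see
\cite{LS}), and Theorem~\ref{main} shows that its boundary is effective on
$\calC^\circ$. We conclude by Koll\'ar's method~\cite{Ko93}, using the
semi-ampleness theorem of~\cite{BFMT} and the bound for the transcendental
rank in~\cite{HLS}. These two preprints are not used for Theorem~\ref{main}.

\section{Preliminary}

Schemes are of finite type over $\C$, and their points are closed unless
called generic. For singularities of pairs we refer to~\cite{KM}.

\begin{defn}\label{fam}
A {\em family of klt Calabi--Yau pairs} $f\colon (X,B)\to S$ over a reduced
scheme $S$ consists of the following data:
\begin{itemize}
\item[(1)] A flat projective morphism $f\colon X\to S$ with normal connected
fibers of dimension $n\ge 1$. We denote by $U\subseteq X$ the locus where
$f$ is smooth.
\item[(2)] An integer $r\ge 2$ and a relative effective Cartier divisor $D$
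on $U$, such that $\omega_{U/S}^{\otimes r}(D)$ has a nowhere vanishing
section $\sigma$, locally over $S$. We set $B=\frac1r D$.
\end{itemize}
We require that $(X_s,B_s)$ is klt for every $s\in S$, where $rB_s$ is the
closure of $D|_{U_s}$.
\end{defn}

The integer $r$ need not be minimal, and the definition is stable under
reduced base change. The fibers have rational singularities. Thus $f$ is
Cohen--Macaulay, $\omega:=\omega_{X/S}$ commutes with base change, and the
trace $R^nf_*\omega\to\calO_S$ is an isomorphism. Moreover,
$h^1(\calO_{X_s})$ is locally constant~\cite[Section 7]{KK}. Functions on $U$
extend to $X$, so $\sigma$ is unique up to a unit of $S$. If $S$ is
non-singular, the discriminant of $f$ vanishes by inversion of adjunction,
and $\sigma$ is a local generator of $r$ times the moduli part of~\cite{Am04}.

A {\em logarithmic derivation at} $s$ is a $\C$-derivation
$\delta\colon\calO_U\to\calO_{U_s}$ such that $\delta(g)\in g\calO_{U_s}$ for
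each local equation $g$ of $D$. Since $H^0(\calO_{U_s})=\C$, the composition
$\delta\circ f^*$ is a tangent vector $v\in T_sS$, and we say that $v$
{\em lifts}. This means that the first order deformation of $(U_s,D_s)$ along
$v$ is trivial. The {\em Kodaira--Spencer map is injective} at $s$ if no
non-zero tangent vector lifts. The logarithmic derivations with $v=0$ form
the space $\mathfrak a_s$ of vector fields on $U_s$ which are tangent to
$D_s$.

We use the following extension property. A continuous function on a reduced
complex space is plurisubharmonic if it is so on a dense non-singular Zariski
open subset (\cite[\S 1]{De}, \cite{FN}).

\section{The root cover}

In Sections 2--4, $f\colon (X,B)\to S$ is a family of klt Calabi--Yau pairs,
$S$ is affine, and $\sigma$ is fixed.

If $e_1,\ldots,e_r$ are local sections of $\omega$, then
$e_1\cdots e_r/\sigma$ is a regular function on $U$, hence on $X$. Identify
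each product $e_1\cdots e_r$ with this function in the symmetric algebra of
$\omega$. The quotient is a finite $\Z/r$-graded $\calO_X$-algebra, and it
defines a finite morphism
$$
\pi\colon X'\to X
$$
with an action of $\mu_r$. A local section $e$ of $\omega$ defines a function
$y_e$ of weight one on $X'$. If $e$ is a generator on an open subset of $U$
and $\sigma=e^r/g$, then $X'$ has the equation $y^r=g$, where $y=y_e$. The
relative form $\Omega=e/y$ does not depend on $e$, and it has weight $-1$.

For $s\in S$, let $V_s$ be an equivariant projective resolution of the closure
of $\pi^{-1}(U_s)$. It may be disconnected. We have
\begin{equation}\label{norm}
\|\Omega_s\|^2:=\int_{V_s}|\Omega_s|^2=re^{-\varphi(s)}.
\end{equation}
This is finite since $(X_s,B_s)$ is klt, so $\Omega_s$ is regular on $V_s$.
A rational top form of weight $-1$ can be written $a\Omega_s$ with
$a\in\C(X_s)$. Since $B_s\ge0$, it is locally square integrable over an open
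subset of $X_s$ exactly when $a$ is regular there. Therefore the part of
weight $-1$ of the direct image of $\omega_{V_s}$ is
$\calO_{X_s}\cdot\Omega_s$.

\begin{lem}\label{vf} (cf.~\cite{Am05})
We have $\dim\mathfrak a_s=h^1(\calO_{X_s})$. In particular,
$\dim\mathfrak a_s$ is locally constant on $S$.
\end{lem}

\begin{proof}
We may assume that $V_s$ is the functorial resolution of the normalization. A
field $\delta\in\mathfrak a_s$ lifts to $\pi^{-1}(U_s)$ by the rule
$\delta(y)=y\,\delta(g)/(rg)$. It then lifts to the normalization by
Seidenberg's theorem, extends in codimension two, and lifts to
$V_s$~\cite[Section 4]{GKK}. Thus $\iota_\delta\Omega_s$ is a regular
$(n-1)$-form of weight $-1$.

Conversely, such a form $u$ defines a vector field $\delta$ on $X_s$ by
$da\wedge u=\delta(a)\Omega_s$. The form $dy\wedge u$ is regular and
invariant, so it equals $ce=cy\Omega_s$ with $c$ regular. Then
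$\delta(g)=rcg$, and $\delta\in\mathfrak a_s$. The two constructions are
mutually inverse. Hodge symmetry, Serre duality and Grauert--Riemenschneider
vanishing now give
$$
\dim\mathfrak a_s=h^0(\Omega^{n-1}_{V_s})_{-1}=h^{n-1}(\calO_{V_s})_{1}
=h^1(\omega_{V_s})_{-1}=h^1(\calO_{X_s}),
$$
where the subscripts are weights.
\end{proof}

Over a dense non-singular open subset $S^\circ\subseteq S$, the $V_s$ may be
chosen to be the fibers of a smooth projective morphism $p\colon V\to S^\circ$,
endowed with an equivariant morphism $\rho\colon V\to X'$. Let $\nabla$ be the
Gauss--Manin connection. The form $\Omega_s$ spans the part of weight $-1$ of
$H^{n,0}(V_s)$. Hence for $\xi\in T_sS^\circ$ we have
$$
\nabla_\xi\Omega\in\C\,\Omega_s+\theta_\xi,\qquad
\theta_\xi=\kappa_\xi\lrcorner\,\Omega_s\in H^{n-1,1}(V_s),
$$
where $\kappa_\xi\in H^1(T_{V_s})$ is the Kodaira--Spencer class of $p$. The
classes $\Omega_s$ and $\theta_\xi$ are primitive for every relative
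polarization of $V$. By the Hodge--Riemann relations, the Hodge norm of
$\theta_\xi$ is given by the cup product, so it does not depend on the
polarization. Differentiating~\eqref{norm} gives Griffiths' formula
\begin{equation}\label{curv}
\varphi_{\xi\bar\xi}=\|\theta_\xi\|^2/\|\Omega_s\|^2 .
\end{equation}

\section{Continuity of the Hodge metric}

The results of this section are variants of well known asymptotics (cf.
\cite{Wa}). We include the proofs, since we need them over a singular base.

\begin{lem}\label{curve}
If $S$ is a non-singular curve, then $\varphi$ is continuous.
\end{lem}

\begin{proof}
Let $t$ be a local parameter at a point $o$. By inversion of adjunction,
$(X,B+X_o)$ is plt near $X_o$. On a log resolution, we can cover the special
fiber by charts in which $t=\prod_{i=0}^nx_i^{m_i}$ and
$$
\sigma\otimes(dt/t)^{r}=(\text{unit})\cdot\prod_i x_i^{r(a_i-1)}
(dx_0\wedge\cdots\wedge dx_n)^{r}.
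$$
Here $a_i>0$, except for the strict transform of $X_o$, which has $a_i=0$ and
$m_i=1$. Number the coordinates so that $m_0>0$, and so that $x_0=0$ is the
strict transform if it meets the chart. On each of the $m_0$ sheets of the
fiber over $t\ne0$, the measure $|\sigma_t|^{2/r}$ has density
$$
b(x)\,|x_0|^{2a_0}\prod_{i\ge1}|x_i|^{2a_i-2}
$$
in the coordinates $x_1,\ldots,x_n$, with $b$ continuous. The last product is
locally integrable, and $x_0\to0$ almost everywhere as $t\to 0$. Use a
partition of unity and dominated convergence. The charts with $a_0>0$
contribute zero in the limit, and the others add up to the integral over
$X_o$.
\end{proof}

\begin{prop}\label{cont}
The following properties hold:
\begin{itemize}
\item[(1)] The function $\varphi$ is continuous and plurisubharmonic on $S$.
\item[(2)] Assume that $S$ is non-singular, $S\setminus S^\circ$ is a
non-singular divisor $\{t=0\}$, and the local monodromy of $R^np_*\Q$ is
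unipotent. Then, locally on $S$, the coefficients of $dd^c\varphi$ are bounded
by a power of $|\log|t||$.
\end{itemize}
\end{prop}

\begin{proof}
The function $\varphi$ commutes with base change, and continuity can be
checked after a proper surjective base change. Thus we may work near a point
of a non-singular base, at which $S\setminus S^\circ$ is given by
$t_1\cdots t_k=0$ and the local monodromies are unipotent, with logarithms
$N_1,\ldots,N_k$. In a flat trivialization of the primitive cohomology on the
universal cover, write
$$
\Omega=\exp\Big(\frac1{2\pi i}\sum_jN_j\log t_j\Big)\psi ,
$$
with $\psi$ single valued and holomorphic on $S^\circ$.

By Lemma~\ref{curve}, $\|\Omega\|$ is bounded along each curve which meets
$\{t_j=0\}$ transversely, away from the other components. Schmid's norm
estimates~\cite[Section 6]{Sc} imply that $\psi$ has no pole along these
curves, so $\psi$ extends holomorphically. They also imply that the value of
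$\psi$ at the point of intersection lies in $F^n\cap W_n$, for the limit mixed
Hodge structure. Its image by $N_j$ lies in $F^{n-1}\cap W_{n-2}$. This space
is zero, since all Hodge types $(a,b)$ have $b\ge0$. Therefore
\begin{equation}\label{div}
t_j \text{ divides } N_j\psi .
\end{equation}

The $N_j$ commute and are skew for the cup product. Hence $\|\Omega\|^2$ is a
finite linear combination of the functions
$$
\Big(\int N_1^{b_1}\cdots N_k^{b_k}\psi\cup\bar\psi\Big)
\prod_j(\log|t_j|)^{b_j}.
$$
By~\eqref{div}, each of them extends continuously. Apply Lemma~\ref{curve} to
a general curve through a boundary point: the extension coincides there with
$re^{-\varphi}$. Thus $\varphi$ is continuous. It is plurisubharmonic on
$S^\circ$ by~\eqref{curv}, hence on $S$.

In case (2), \eqref{div} shows that $\nabla\Omega$ has no pole in the
canonical extension. Its Hodge norm has therefore at most logarithmic growth.
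The claim follows from~\eqref{curv} and (1).
\end{proof}

\section{Differentials of the base}

We prove Theorem~\ref{main} in this section. Let $\calP$ be the part of weight
one of $\pi_*\Omega^1_{X'}$, where $\Omega^1_{X'}$ is the sheaf of K\"ahler
differentials over $\C$. We do not pass to a reflexive hull. Let $\calK$ be the
image of the homomorphism
$$
f^*\Omega^1_S\otimes\omega\to\calP,\qquad \alpha\otimes e\mapsto y_e\alpha ,
$$
and consider the exact sequence of coherent sheaves on $X$
\begin{equation}\label{seq}
0\to\calK\to\calP\to\calQ\to0 .
\end{equation}
Locally on $U$, the equation $y^r=g$ gives
\begin{equation}\label{loc}
\calP=\big(y\,\Omega^1_U\oplus\calO_U\,dy\big)\big/
\calO_U\,(rg\,dy-y\,dg).
\end{equation}
Since $g$ is not a zero divisor, $f^*\Omega^1_S\otimes\omega\to\calK$ is an
isomorphism over $U$. The fibers of $X\setminus U\to S$ have dimension at most
$n-2$, and $R^nf_*$ is right exact. Therefore
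$$
R^nf_*\calK=\Omega^1_S\otimes R^nf_*\omega=\Omega^1_S .
$$
We obtain a boundary map
$$
\partial\colon R^{n-1}f_*\calQ\to\Omega^1_S .
$$

\begin{prop}\label{surj}
The map $\partial$ is surjective near $s$ if and only if the Kodaira--Spencer
map is injective at $s$.
\end{prop}

\begin{proof}
Let $\mathcal F$ be a coherent sheaf on $X$. Top direct images commute with
base change, so Serre duality gives
$$
(R^nf_*\mathcal F\otimes\C(s))^*=\Hom(\mathcal F,\omega_{X_s})
=\Hom(\mathcal F|_U,\omega_{U_s}).
$$
For the last equality we use that $\omega_{X_s}$ is reflexive.
By~\eqref{loc}, a homomorphism $\calP|_U\to\omega_{U_s}$ is locally of the
form
$$
y\,da\mapsto\delta(a)e,\qquad dy\mapsto ce,\qquad \delta(g)=rcg,
$$
where $\delta\colon\calO_U\to\calO_{U_s}$ is a derivation. It does not depend
on the choice of $e$, and it determines $c$. Thus
$(R^nf_*\calP\otimes\C(s))^*$ is the space of logarithmic derivations at $s$,
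and $(R^nf_*\calQ\otimes\C(s))^*=\mathfrak a_s$.

Since $S$ is reduced, Lemma~\ref{vf} implies that $R^nf_*\calQ$ is locally
free. Therefore the exact sequence
$$
0\to\operatorname{Coker}\partial\to R^nf_*\calP\to R^nf_*\calQ\to0
$$
splits. It follows that $\operatorname{Coker}\partial\otimes\C(s)$ has the
same dimension as the space of tangent vectors which lift. We conclude by
Nakayama's lemma.
\end{proof}

The next estimate needs no assumption on the Kodaira--Spencer map.

\begin{thm}\label{est}
Let $\alpha=\partial\eta$, with $\eta\in H^{n-1}(X,\calQ)$, and let
$\Sigma\subset S$ be compact. Then there exists a constant $C$ such that
$$
|\alpha(\xi)|^2\le C\varphi_{\xi\bar\xi}
$$
for every $s\in\Sigma\cap S^\circ$ and every $\xi\in T_sS$.
\end{thm}

\begin{proof}
The natural map $\calQ\to\pi_*\Omega^1_{X'/S}$ sends $\eta$ to a class
$\eta'\in H^{n-1}(X',\Omega^1_{X'/S})$. For $s\in S^\circ$, let
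$\eta_s\in H^{n-1}(V_s,\Omega^1_{V_s})$ be its pull back.

{\em Step 1:} We claim that there is a constant $c>0$, depending only on $n$
and $r$, such that
\begin{equation}\label{pair}
\Big|\int_{V_s}\eta_s\cup\theta_\xi\Big|=c\,|\alpha(\xi)| .
\end{equation}
Pull back of differentials maps~\eqref{seq} to the sequence
$$
0\to p^*\Omega^1_{S^\circ}\to\Omega^1_V\to\Omega^1_{V/S^\circ}\to0 ,
$$
whose boundary map is contraction with the Kodaira--Spencer class. On the left
hand terms, the map is induced by $e\mapsto y_e$. Let
$\tau\in H^n(X_s,\omega_{X_s})$ be the class of trace one. The compatibility
of the two boundary maps reads
$$
\kappa_\xi\lrcorner\,\eta_s=\pm\,\alpha(\xi)\,y_\tau
\quad\text{in } H^n(V_s,\calO_{V_s}).
$$
Multiply by $\Omega_s$. There are no holomorphic $(n+1)$-forms on $V_s$, so the
left hand side becomes
$\pm\,\eta_s\cup(\kappa_\xi\lrcorner\,\Omega_s)=\pm\,\eta_s\cup\theta_\xi$.
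On the right hand side, $y_e\Omega_s$ is the pull back of the form $e$. Thus
$y_\tau\Omega_s$ is the pull back of $\tau$, and its trace is the degree $r$
of $V_s\to X_s$. This proves~\eqref{pair}.

{\em Step 2:} We represent the classes $\eta_s$ by bounded forms. Embed $S$ in
$\C^l$, and $X'$ in $\bP^N\times\C^l$ over $\C^l$. Choose a finite affine
cover $\{O_i\}$ of the ambient space, and represent $\eta'$ by a \v Cech
cocycle. Its components are K\"ahler differentials on affine open subsets of
$X'$. Hence they lift to regular one-forms $\eta_{i_0\ldots i_{n-1}}$ on the
intersections of the $O_i$. For a partition of unity $\{\chi_i\}$, set
$$
\tilde\eta=\sum\chi_{i_0}\,\bar\partial\chi_{i_1}\wedge\cdots\wedge
\bar\partial\chi_{i_{n-1}}\wedge\eta_{i_0\ldots i_{n-1}} .
$$
This is a smooth $(1,n-1)$-form on $\bP^N\times\C^l$. The cocycle condition
holds after pull back to $V_s$. Therefore $\rho_s^*\tilde\eta$ is
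$\bar\partial$-closed and represents $\pm\eta_s$.

Let $\beta$ be the Fubini--Study form. By compactness, the restriction of
$\tilde\eta$ to $\bP^N\times\{s\}$ has pointwise norm at most $C_1$ for all
$s\in\Sigma$. Moreover, $\int_{V_s}\rho_s^*\beta^n$ is at most the degree of
$X'_s$, which is bounded by a constant $C_2$.

{\em Step 3:} Fix $s\in\Sigma\cap S^\circ$, and let $\beta'$ be a K\"ahler
form on $V_s$ in the class of a relative polarization. For a small rational
number $\epsilon>0$, the K\"ahler form
$\beta_\epsilon=\rho_s^*\beta+\epsilon\beta'$ has volume at most $C_2+1$. The
map $\rho_s\colon(V_s,\beta_\epsilon)\to(\bP^N,\beta)$ does not increase
lengths, so $|\rho_s^*\tilde\eta|\le C_1$ pointwise. The class $\theta_\xi$ is
primitive for $\beta_\epsilon$, so its harmonic representative has $L^2$-norm
$\|\theta_\xi\|$. The Cauchy--Schwarz inequality gives
$$
\Big|\int_{V_s}\eta_s\cup\theta_\xi\Big|^2\le C_3\|\theta_\xi\|^2
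=C_3\,re^{-\varphi(s)}\varphi_{\xi\bar\xi},
$$
with $C_3$ independent of $s$ and $\xi$. Here we used~\eqref{norm}
and~\eqref{curv}. By Proposition~\ref{cont}, $\varphi$ is bounded on $\Sigma$.
The result now follows from~\eqref{pair}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The first assertion is Proposition~\ref{cont}(1). Assume that the
Kodaira--Spencer map is injective at $o$. By Proposition~\ref{surj}, we may
shrink $S$ so that $\Omega^1_S$ is generated by finitely many forms
$\partial\eta$. Near $o$, each $dz_j$ is a combination of them with bounded
coefficients. By Theorem~\ref{est},
$$
\sum_j|dz_j(\xi)|^2\le C\varphi_{\xi\bar\xi}
$$
at the points of $S^\circ$ close to $o$. Thus $\varphi-C^{-1}\sum_j|z_j|^2$ is
plurisubharmonic on a dense Zariski open subset of a neighborhood of $o$.
Being continuous, it is plurisubharmonic on the whole neighborhood.
\end{proof}

\begin{exmp}
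Let $X$ be non-singular, let $S$ be a non-singular curve with parameter $t$ at
$o$, and assume that $X_o$ is singular. A lifting of $\partial/\partial t$
would extend to a derivation $\delta\colon\calO_X\to\calO_{X_o}$ with
$\delta(t)=1$. This is impossible, since $dt$ vanishes at the singular points.
Therefore $\varphi_{t\bar t}\ge\epsilon>0$ near $o$, however fast the periods
of the vanishing cycles tend to zero.
\end{exmp}

\section{An auxiliary freeness theorem}

We adapt Koll\'ar's effective base point free theorem~\cite{Ko93} to
boundaries which are controlled only over an open subset.

\begin{prop}\label{free}
Let $\mu\colon W\to Z$ be a birational morphism of projective varieties of
dimension $h$, with $W$ non-singular and $Z$ normal. Let $Z^\circ\subseteq Z$
be a non-empty open subset, and set $W^\circ=\mu^{-1}(Z^\circ)$. Let $P$ be a
Cartier divisor on $W$, and let $\Delta$ be a $\Q$-divisor with simple normal
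crossings support. Assume the following:
\begin{itemize}
\item[(1)] $P$ is $\Q$-linearly equivalent to the pull back of an ample
$\Q$-divisor.
\item[(2)] $aP-(K_W+\Delta)$ is nef, for a positive integer $a$.
\item[(3)] $\lceil-\Delta\rceil|_{W^\circ}$ is effective and $\mu$-exceptional.
\end{itemize}
Then $\calO_{W^\circ}(mP)$ is generated by global sections, for a positive
integer $m$ which depends only on $h$ and $a$.
\end{prop}

\begin{proof}
By (1), a power of a section of $kP$ over the inverse image of an open subset
of $Z$ comes from $Z$. Hence its zero set is a union of fibers. For the same
reason, a rational section whose poles are exceptional is regular. Let
$\mu^{-1}(Z_m)$ be the base locus of $H^0(W^\circ,mP)$, where
$Z_m\subseteq Z^\circ$ is closed.

We claim that for each irreducible component $\Gamma$ of $Z_m$ there is an
integer $k$ with
$$
k_0\le k\le k_0+h,\qquad k_0=a+1+(h+1)m,
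$$
such that $\Gamma\not\subseteq Z_k$. If $m'=m\prod_{k=k_0}^{k_0+h}k$, it
follows that $Z_{m'}$ is contained in $Z_m$ and contains none of its
components. Starting with $m=1$, we reach the empty set in $h+1$ steps.

Assume first that $\Gamma=Z^\circ$. By Kawamata--Viehweg vanishing,
$h^0(W,kP+\lceil-\Delta\rceil)$ is a polynomial of degree $h$ for $k>a$. So it
is non-zero for some $k$ in the given range, and the claim follows from (3).

Assume now that $\Gamma\ne Z^\circ$, and let $\gamma$ be its generic point. We
may replace $W$ by a higher model and $\Delta$ by its log pull back. Choose a
finite dimensional subspace of $H^0(W^\circ,mP)$ with base locus
$\mu^{-1}(Z_m)$, and regard it as a space of rational sections on $W$. We may
assume that it gives a decomposition $mP\sim A+F$ with $A$ free. The divisor
$F$ is effective on $W^\circ$, where its support is $\mu^{-1}(Z_m)$. We may
also assume that $P\sim_\Q H+G$, with $H$ ample and $G$ effective, and that
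$\Delta,F,G$ are supported by one simple normal crossings divisor. Set
$$
c=\min\frac{1-\mult_E\Delta}{\mult_EF}>0,
$$
where $E$ runs over the components of $F$ with $\gamma\in\mu(E)$. For these
components, $\mu(E)=\overline\Gamma$.

{\em Step 1:} We show that $c\le h+1$. Choose $h+1$ sections $s_i$ in our
subspace which generate $\calO_W(A)$. Their Koszul complex is exact. After a
twist, its terms are direct sums of the sheaves
$$
\mathcal F_j=\calO_W\big(\lceil-\Delta\rceil+jA-(h+1)mP\big),\qquad
0\le j\le h+1 .
$$
These have no higher direct images on $Z$, by relative Kawamata--Viehweg
vanishing. Thus $\mu_*\mathcal F_h^{\oplus(h+1)}\to\mu_*\mathcal F_{h+1}$ is
surjective. If $c>h+1$, then $\lceil-\Delta\rceil-(h+1)F$ is effective over a
neighborhood of $\gamma$, so $1$ is a section of $\mathcal F_{h+1}$ there. We
get $1=\sum s_iu_i$, where the $u_i$ are sections of $-mP$, regular by (3).
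This is absurd, since the $s_i$ vanish over $\gamma$.

{\em Step 2:} After perturbing $G$, we can choose rational numbers
$0<\epsilon\ll1$ and $0<c'\le c$ such that
$$
\Delta'=\Delta+\epsilon G+c'F
$$
has the following property. Among the prime divisors whose image contains
$\gamma$, one component $E$ of $F$ has multiplicity one in $\Delta'$, and all
the others have multiplicity less than one. For $k\ge k_0$, the divisor
$$
kP-K_W-\Delta'\sim_\Q(aP-K_W-\Delta)+(k-a-\epsilon-c'm)P+\epsilon H+c'A
$$
is ample. Set $R=\lceil-\Delta'\rceil+E$. By Kawamata--Viehweg vanishing, the
restriction map
$$
H^0(W,kP+R)\to H^0(E,(kP+R)|_E)
$$
is surjective, and the dimension of the target is a polynomial in $k\ge k_0$
of degree less than $h$. The divisor $R$ does not contain $E$, and $R|_E$ is
effective over $\gamma$. Hence $\mu_*\calO_E(R)\ne0$, and the polynomial is
not zero, by (1).

For some $k$ in the given range, there is therefore a section of $kP+R$ which
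does not vanish along $E$. On $W^\circ$ we have $R\le\lceil-\Delta\rceil$, so
this section belongs to $H^0(W^\circ,kP)$. It does not vanish at the generic
point of $E$, so $\Gamma\not\subseteq Z_k$.
\end{proof}

\section{Moduli of Calabi--Yau varieties}

We prove Theorem~\ref{eff} and Corollary~\ref{unob} in this section. Let $X$
be a projective $n$-fold with canonical singularities and trivial canonical
sheaf, and let $V\to X$ be a resolution. Denote by $T(X)$ the smallest rational
Hodge substructure of $H^n(V,\Q)$ whose complexification contains
$H^{n,0}(V)$. It is irreducible and independent of $V$. We use the following
two results.

\begin{thm}\cite[Theorem 1.1(i)]{HLS}\label{rk}
The dimension of $T(X)$ is at most a constant $B_n$, which depends only on $n$.
\end{thm}

\begin{thm}\cite{BFMT}\label{bs}
The moduli part of an lc-trivial fibration whose boundary is effective over
the generic point of the base is b-semi-ample.
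\end{thm}

The stack $\calM$ is a separated Deligne--Mumford stack, locally of finite
type (see~\cite[Chapter 8]{Vi}). Since $H^1(\calO_X)=H^2(\calO_X)=0$, its local
deformation space at $X$ is the deformation space of $X$ without the
polarization. Thus a chart $S\to\calC$ carries a family as in
Definition~\ref{fam}, with $B=0$, and its Kodaira--Spencer map is injective
wherever $\calC\to\calM$ is unramified.

Let $\calC$ be as in Theorem~\ref{eff}, and let $h=\dim\calC$. On a dense open
substack there is a polarizable integral variation of Hodge structure $\bT$
whose very general stalk is $T(X)$. We have $F^n\bT=\lambda$.

\begin{lem}\label{ks}
The differential of the period map
$$
\theta\colon T_\calC\to\Hom(F^n\bT,F^{n-1}\bT/F^n\bT)
$$
is generically an isomorphism. In particular, $h\le B_n$.
\end{lem}

\begin{proof}
It is generically injective, by Theorem~\ref{main} and~\eqref{curv}. Let $X$
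be a very general member, and let $U$ be its smooth locus. It suffices to show
that $\dim T(X)^{n-1,1}\le h$.

Let $\nu\colon V\to X$ be a log resolution which is an isomorphism over $U$,
with reduced exceptional divisor $E$. Since $T(X)$ is irreducible, it injects
into $H^n(U,\Q)$. By strictness, $T(X)^{n-1,1}$ injects into
$H^1(V,\Omega^{n-1}_V(\log E))$. The group $H^1_E(V,\Omega^{n-1}_V(\log E))$ is
dual to $R^{n-1}\nu_*\Omega^1_V(\log E)(-E)$, which vanishes for isolated Du
Bois singularities~\cite{St}. Hence $T(X)^{n-1,1}$ injects into
$$
H^1(U,\Omega^{n-1}_U)\simeq H^1(U,T_U)\simeq\Ext^1(\Omega^1_X,\calO_X).
$$
The last isomorphism holds since $X$ has depth $n\ge3$ at its singular
points~\cite{Sch}. This space has dimension $h$, because $X$ is unobstructed.
\end{proof}

Let $M$ be the coarse moduli space of $\calC$, a normal separated algebraic
space. Choose a non-singular projective variety $W$, with an open subset $W_M$
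and a proper birational morphism $W_M\to M$. We may assume that there is an
open subset $W_0\subseteq W_M$, mapping isomorphically onto its image, with the
following properties: $W\setminus W_0$ is a simple normal crossings divisor,
$\calC$ is a gerbe over $W_0$, and both $\bT$ and $\theta^{-1}$ are defined
over $W_0$.

Let $G$ be the generic stabilizer. For $q=n,n-1$, let $e_q$ be the order of the
character of $G$ on $\det F^q\bT$. Then
$$
\bT_q=\Big(\big({\textstyle\bigwedge}^{\rank F^q}\,\bT\big)^{\otimes e_q}\Big)^G
$$
is a polarizable integral variation of Hodge structure on $W_0$, and its top
Hodge piece is the line bundle $(\det F^q\bT)^{\otimes e_q}$. Choose a non-zero
rational section $s_q$ of it. Define a $\Q$-divisor on $W$ whose multiplicity
at a prime divisor $\{t=0\}$ is the number $c$ such that
$$
\|s_q\|^{1/e_q}=|t|^{c+o(1)}
$$
near its general point. We denote this $\Q$-divisor by $L$ if $q=n$, and by $N$
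if $q=n-1$.

We recall the standard properties of these divisors (\cite{CKS},
\cite[Section 5]{Ko85}). On a non-singular generically finite cover with simple
normal crossings boundary and unipotent local monodromies, they pull back to
the canonical extensions of $\det F^q\bT$. The Hodge metrics have semi-positive
curvature~\cite{Gr}, they extend to singular metrics with plurisubharmonic
weights, and $L$ and $N$ are nef.

\begin{lem}\label{bb}
The following properties hold:
\begin{itemize}
\item[(1)] $bL$ is Cartier, for a positive integer $b$ which depends only on
$n$ and is divisible by $e_n$.
\item[(2)] $L|_{W_M}$ is the pull back of the $\Q$-Cartier divisor on $M$
defined by $\lambda$ and $s_n$.
\item[(3)] $L$ is semi-ample and defines a birational contraction
$\mu\colon W\to Z$. The space $M$ is an open subset of $Z$, with
$\mu^{-1}(M)=W_M$.
\end{itemize}
\end{lem}

\begin{proof}
(1) The values of the character of $G$ on $\lambda$ are eigenvalues of
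rational matrices of size at most $B_n$. Thus $e_n$ is bounded, and so is the
rank of $\bT_n$. The eigenvalues of its local monodromies are then roots of
unity of bounded order. This bounds the denominators of $L$.

(2) By Proposition~\ref{cont}, a local generator of $\lambda$ on a chart of
$\calC$ has continuous positive norm. Hence the growth of $\|s_n\|$ is given by
the divisor of $s_n$.

(3) On a suitable generically finite cover of $W$, the pull back of $L$ is the
moduli part of a $K$-trivial fibration with zero horizontal boundary, and the
moduli b-divisor descends to this cover~\cite{Am04}. It is semi-ample by
Theorem~\ref{bs}, hence so is $L$. Let $\mu\colon W\to Z$ be the associated
contraction. By (2), $\mu|_{W_M}$ factors through a morphism $M\to Z$.

Suppose that this morphism contracts a curve. Then there is a complete curve
$\Gamma\subset W$ with $L\cdot\Gamma=0$, such that $\Gamma\cap W_M$ has
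one-dimensional image in $M$. The Hodge metric on $L$ is continuous over $W_M$,
so it restricts to a semi-positive singular metric on the normalization of
$\Gamma$. Its curvature is zero, since the degree is zero. On the other hand, a
cover of an open subset of $\Gamma$ has a quasi-finite, hence generically
unramified, morphism to $\calM$. By Theorem~\ref{main}, the curvature is
strictly positive there. This is a contradiction.

Therefore $M\to Z$ is quasi-finite, and $\mu$ is birational. By Zariski's main
theorem, $M\to Z$ is an open embedding. Finally, $W_M$ is proper over $M$ and
dense in $\mu^{-1}(M)$, so the two coincide.
\end{proof}

Let $M^\circ\subseteq M$ be the image of $\calC^\circ$. We now write the
canonical bundle formula of the moduli space.

\begin{prop}\label{cbf}
There exists a $\Q$-divisor $\Delta$, supported by $W\setminus W_0$, such that
\begin{itemize}
\item[(1)] $K_W+\Delta+N\sim_\Q(h+1)L$.
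\item[(2)] $\mult_E\Delta<1$ for every prime divisor $E$ which meets $W_M$.
\item[(3)] $\mult_E\Delta\ge0$ if $E$ is the strict transform of a prime
divisor of $M^\circ$.
\end{itemize}
\end{prop}

\begin{proof}
Over $W_0$, the determinant of $\theta$ is an isomorphism
$$
\det T_\calC\simeq\det F^{n-1}\bT\otimes\lambda^{\otimes-(h+1)} .
$$
By~\eqref{curv}, the image of a coordinate frame has square norm
$\det(\varphi_{i\bar j})$. Define $\delta=\mult_E\Delta$ by
$$
\det(\varphi_{i\bar j})=|t|^{-2\delta+o(1)},
$$
in coordinates $(t,w)$ near the general point of $E=\{t=0\}$. Then (1) follows
from the definitions of $L$ and $N$. After a base change $t=\tau^k$, the same
determinant computed in the coordinates $(\tau,w)$ is
\begin{equation}\label{det}
|\tau|^{2(k-1-k\delta)+o(1)} .
\end{equation}

Assume that $E$ meets $W_M$. Near the general point of $E$, and after a
suitable base change $t=\tau^k$, the map to $M$ lifts to $\calC$ and the
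monodromy of the induced family is unipotent. By Proposition~\ref{cont}(2),
\eqref{det} has at most logarithmic growth. Hence $\delta\le1-\frac1k<1$.

Assume that $E$ is the strict transform of a prime divisor of $M^\circ$. Near
its general point, a chart of $\calC$ is non-singular, and it maps to $W$ by
$t=\tau^k$, for a possibly different $k$. This chart is unramified over
$\calM$, since the divisor is not cuspidal. By Theorem~\ref{main}, \eqref{det}
is bounded below by a positive constant. Hence $\delta\ge1-\frac1k\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{eff}]
We apply Proposition~\ref{free} to $\mu\colon W\to Z$, with $Z^\circ=M^\circ$,
$P=bL$ and $a=h+1$. Its first assumption holds by Lemma~\ref{bb}. The divisor
$$
aP-(K_W+\Delta)\sim_\Q(h+1)(b-1)L+N
$$
is nef. By Proposition~\ref{cbf}, $\lceil-\Delta\rceil$ is effective and
exceptional over $M^\circ$. Since $h\le B_n$, there is a multiple $m$ of $b$,
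depending only on $n$, such that $\calO(mL)$ is generated by its sections over
$\mu^{-1}(M^\circ)$.

Such a section is a rational function $u$ with $(u)+mL\ge0$ over $M^\circ$.
By Lemma~\ref{bb}(2), this divisor is the pull back of the divisor on $M^\circ$
defined by the rational section $us_n^{m/e_n}$ of $\lambda^{\otimes m}$. Since
$\calC^\circ$ is normal, these sections are regular, and they have no common
zeros.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{unob}]
A relatively ample line bundle defines a morphism from $Y$ to the smooth locus
of $\calM$. Its image lies in a connected quasi-compact open substack $\calC$
of this locus. The general member of $\calC$ has at most isolated
singularities, since this is an open condition. There are no cuspidal divisors,
so Theorem~\ref{eff} applies with $\calC^\circ=\calC$. We pull back the
sections to $Y$.

A terminal threefold $X$ with $\omega_X\simeq\calO_X$ and $H^1(\calO_X)=0$ has
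isolated singularities, and $H^2(\calO_X)=0$ by duality. Its deformations are
unobstructed by Namikawa's theorem~\cite{Na}. This gives the last assertion.
\end{proof}

\begin{rem}
The hypothesis that a divisor is not cuspidal is used only in
Proposition~\ref{cbf}(3). Along a cuspidal divisor, Theorem~\ref{est} bounds
the Weil--Petersson form from below by a form which degenerates on the
normalization. We do not know how to control the negative part of $\Delta$
there.
\end{rem}

\end{document}
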